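\documentclass{amsart}
\usepackage[hmargin=3.2cm,top=3cm,bottom=3cm,includehead]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newcommand\R{{\mathbb R}}
\newcommand\T{{\mathbb T}}
\newcommand\Sp{{\mathbb S}}
\newcommand\HH{{\mathcal H}}
\newcommand\EE{{\mathcal E}}
\newcommand\II{{\mathcal I}}
\newcommand\RR{{\mathcal R}}
\newcommand\MM{{\mathcal M}}
\newcommand\TT{{\mathsf T}}
\newcommand\hh{{\mathsf h}}
\newcommand\bb{{\mathsf b}}
\newcommand\aaa{{\mathsf a}}
\newcommand\eps{\varepsilon}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

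\title[The compressible Euler limit in the energy space]{Landau and Boltzmann equations near local equilibria: the compressible Euler limit in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the three-dimensional compressible Euler equations from large weak solutions of the Landau equation with soft or Coulomb potentials, and of the Boltzmann equation, hard spheres included. No velocity moment beyond the energy is assumed or estimated. For particles obeying the Pauli exclusion principle the result is unconditional: if the initial data converge in the energy space to a local equilibrium, so do the solutions, as long as the Euler solution is smooth. The rate is explicit, and the semiclassical limit can be taken simultaneously. For classical particles we need one more hypothesis, such as an $L^p$ bound, with any $p>1$, that may grow like any power of the inverse Knudsen number for well-prepared data. The proof uses a relative entropy weighted by the fluid temperature. This weight removes the cubic moment that has blocked the relative entropy method for this limit.
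\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Landau equation}
We consider a density $F=F(t,x,v)\ge0$ of particles with position $x\in\T^3$ and velocity $v\in\R^3$, governed by
\begin{equation}\label{eq:kin}
\partial_tF+v\cdot\nabla_xF=\frac1\eps\,Q(F),\qquad F_{|t=0}=F_0,
\end{equation}
where $\eps\in(0,1]$ is the Knudsen number. A second parameter $\delta\in[0,1]$ measures the effect of the exclusion principle. The value $\delta=0$ corresponds to classical particles. A positive value corresponds to fermions, such as the electrons of a plasma, and then $F\le1/\delta$. We write $\sigma(s)=s(1-\delta s)$, $z=v-v_*$ and $F_*=F(v_*)$.

Our main example is the Landau operator
\begin{equation}\label{eq:QL}
Q(F)=\nabla_v\cdot\int_{\R^3}|z|^{\gamma+2}\Big(I-\frac{z\otimes z}{|z|^2}\Big)\big\{\sigma(F_*)\nabla F-\sigma(F)(\nabla F)_*\big\}\,dv_*,\qquad -3\le\gamma\le0.
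\end{equation}
The Coulomb potential is the case $\gamma=-3$. We also treat the Boltzmann operator
\begin{equation}\label{eq:QB}
Q(F)=\iint_{\R^3\times\Sp^2}B\,(G'-G)\,d\varsigma\,dv_*,\qquad
\begin{aligned}
G&=FF_*(1-\delta F')(1-\delta F'_*),\\
G'&=F'F'_*(1-\delta F)(1-\delta F_*).
\end{aligned}
\end{equation}
Here $d\varsigma$ is the uniform probability measure, and $v',v_*'=\frac12(v+v_*\pm|z|\varsigma)$. The kernel $B$ is a function of $|z|$ and $z\cdot\varsigma$ such that, for some $b>0$,
\begin{equation}\label{eq:B}
B\ge b\,\min(|z|,|z|^{-3}).
\end{equation}
This covers hard spheres, and hard and soft potentials with or without angular cutoff.

Both operators conserve mass, momentum and energy. They dissipate the entropy with density
$$
\eta(s)=s\log s+\delta^{-1}(1-\delta s)\log(1-\delta s),\qquad\text{read as }s\log s-s\text{ if }\delta=0.
$$
The dissipation $D(F)=-\int Q(F)\,\eta'(F)\,dv$ is given in the Landau case by
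\begin{equation}\label{eq:DL}
D(F)=\frac12\iint\frac{|z|^\gamma\,|J(F)|^2}{\sigma(F)\sigma(F_*)}\,dv\,dv_*,\qquad
J(F)=z\wedge\big\{\nabla_v[F\sigma(F_*)]-\nabla_{v_*}[\sigma(F)F_*]\big\}.
\end{equation}
We set $0/0=0$, and $D(F)=\infty$ if the distribution $J(F)$ is not a function. In the Boltzmann case,
\begin{equation}\label{eq:DB}
D(F)=\frac14\iiint B\,(G'-G)\log\frac{G'}G\,d\varsigma\,dv\,dv_*.
\end{equation}
The dissipation vanishes on the equilibria
\begin{equation}\label{eq:M}
M=\frac1{\delta+\exp\big(\frac{|v-U|^2}{2\Theta}-\alpha\big)},\qquad\alpha\in\R,\quad U\in\R^3,\quad\Theta>0,
\end{equation}
which are the Maxwellians when $\delta=0$. As $\eps\to0$, one expects $F$ to approach an equilibrium whose parameters depend on $(t,x)$. Its density $\varrho=\int M\,dv$, velocity $U$ and pressure $P=\frac13\int|v-U|^2M\,dv$ should solve
\begin{equation}\label{eq:Euler}
D_t\varrho+\varrho\Div U=0,\qquad\varrho\,D_tU+\nabla P=0,\qquad D_tP+\tfrac53P\Div U=0,
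\end{equation}
with $D_t=\partial_t+U\cdot\nabla_x$. For every $\delta$, this is the usual Euler system of a monatomic gas.

\subsection{Main results}
Our goal is to prove this relaxation to local equilibrium without regularity, smallness or decay assumptions on $F$.

Set $\TT=\partial_t+v\cdot\nabla_x$, and let $L^1_2$ be the space $L^1(\T^3\times\R^3;\la v\ra^2\,dx\,dv)$. We say that a solution of \eqref{eq:kin} on $[0,T]$ is \emph{admissible} if it has the following properties. First, $F\ge0$, $\delta F\le1$, $F\in L^\infty_tL^1_2$, $\eta(F)\in L^\infty_tL^1_{x,v}$ and $v\,\eta(F)\in L^1_{t,x,v}$. Second, for almost every $t$ and every nonnegative $\varphi\in C^1([0,T]\times\T^3)$,
\begin{align}
\Big[\iint\varphi\,\psi F\Big]_0^t&=\int_0^t\!\!\iint\psi F\,\TT\varphi,\qquad\psi=1,v_1,v_2,v_3,\label{eq:cons}\\
\Big[\iint|v|^2F\Big]_0^t&\le0,\label{eq:energy}\\
\Big[\iint\varphi\,\eta(F)\Big]_0^t+\frac1\eps\int_0^t\!\!\int\varphi\,D(F)&\le\int_0^t\!\!\iint\eta(F)\,\TT\varphi.\label{eq:entropy}
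\end{align}
Local conservation of energy is not required. Smooth and rapidly decaying solutions are admissible. For $\delta>0$, the two integrability conditions on $\eta(F)$ follow from the energy bound.

We fix a $C^1$ solution $(\varrho,U,P)$ of \eqref{eq:Euler} on $[0,T]\times\T^3$, of any size, with $\varrho,P>0$. We also fix $\delta_0\in(0,1]$ such that
\begin{equation}\label{eq:Fermi}
P>\frac15\Big(\frac{3\delta_0}{4\pi}\Big)^{2/3}\varrho^{5/3}.
\end{equation}
The right-hand side is the pressure of a Fermi gas at zero temperature. For each $\delta\in[0,\delta_0]$, exactly one local equilibrium $M=M(t,x,v)$ has the moments $(\varrho,U,P)$, see Lemma~\ref{lem:param}. We measure the distance to it by the relative entropy
$$
\HH(t)=\iint h\,dx\,dv,\qquad h=\eta(F)-\eta(M)-\eta'(M)(F-M),
$$
and we put $\zeta=\HH(0)+\eps$.

\begin{thm}\label{thm:main}
Let $Q$ be given by \eqref{eq:QL}, or by \eqref{eq:QB}--\eqref{eq:B}. There is a constant $C$, depending only on the Euler solution, $T$, $\delta_0$ and $b$, with the following property. If $\exp(-\eps^{-1/4})\le\delta\le\delta_0$, then every admissible solution with $\zeta\le1/C$ satisfies
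\begin{equation}\label{eq:main}
\HH(t)+\|F(t)-M(t)\|_{L^1_2}^2\le\zeta\,\exp\Big(C\sqrt{\log\tfrac1{\zeta\delta}}\Big)\qquad\text{for a.e. }t\in[0,T].
\end{equation}
In particular, fix $\delta\in(0,\delta_0]$, and let $F^\eps$ be admissible solutions such that $F_0^\eps\to M(0)$ in $L^1_2$ as $\eps\to0$. Then
$$
F^\eps\to M\quad\text{in }L^\infty(0,T;L^1_2).
$$
Hence their mass, momentum and energy densities converge in $L^\infty(0,T;L^1(\T^3))$ to those of the Euler solution.
\end{thm}

\begin{rem}
Estimate \eqref{eq:main} is preserved under weak limits. It therefore holds for the weak solutions of the Boltzmann equation that are obtained by truncating the kernel, as in \cite{Dol,Lions}, starting from any datum with finite energy. See Section~\ref{sec:weak}. For the Landau--Coulomb equation with $\delta>0$, global smooth solutions with large data were recently constructed by Golding and Henderson \cite{GH}.
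\end{rem}

We now place this result among the known ones.

\smallskip
Relaxation to a global equilibrium is well understood in perturbative regimes. For very soft and Coulomb potentials we refer to Guo \cite{Guo} and to Carrapatoso and Mischler \cite{CM}, whose paper is our starting point. For large inhomogeneous solutions, the convergence rates in \cite{DV} and \cite[Section 1.2]{CM} assume uniform Sobolev bounds and uniform control of high velocity moments. Neither is known. Global regularity holds in the spatially homogeneous case \cite{GS}, but it can fail for inhomogeneous solutions with very hard potentials \cite{BCGJVY,JSWZZ}.

\smallskip
The same two assumptions limit the theory of relaxation to local equilibrium. The Euler limit was proved for analytic data by Nishida \cite{Nishida}, and by a Hilbert expansion by Caflisch \cite{Caflisch}. See \cite{DYY} for the Landau equation and \cite{JZ} for fermions. These works construct particular solutions which stay close to $M$ in strong norms with rapid decay in $v$.

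For general weak solutions, the incompressible limits are known \cite{LM,SR03,GSR}. The compressible Euler limit is a long-standing open problem, see \cite{BGL} and the book \cite{SRbook}. A central obstruction is the heat flux. It is a moment of order three, while only moments of order two are bounded. The same obstruction led Olla, Varadhan and Yau \cite{OVY} to modify the kinetic energy in their derivation of the Euler equations from particles. It also led Nachtergaele and Yau \cite{NY} to assume a bound on large momenta for fermions. The relative entropy results of Berthelin and Vasseur \cite{BV} concern kinetic models of isentropic or isothermal flow, which have no heat flux.

To our knowledge, Theorem~\ref{thm:main} is the first derivation of the full compressible Euler system from a Boltzmann or Landau operator that assumes nothing on the solutions beyond the physical balance laws.

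\smallskip
The dependence on $\delta$ in \eqref{eq:main} is very weak. So the classical Maxwellian can be reached in a single limit.

\begin{cor}[Joint semiclassical and hydrodynamic limit]\label{cor:semi}
Consider admissible solutions such that $\zeta\to0$, $\delta\to0$ and $\log(1/\delta)=o(\log^2\zeta)$. For instance, $\delta$ may be any positive power of $\zeta$. Then $F$ converges in $L^\infty(0,T;L^1_2)$ to the local Maxwellian with moments $(\varrho,U,P)$.
\end{cor}

Our estimates also give the acoustic limit with no relation between the amplitude and the Knudsen number. For weak solutions of the classical Boltzmann equation, this limit is known for amplitudes $O(\sqrt\eps)$, see \cite{JLM}.

\begin{cor}[Acoustic limit at all scalings]\label{cor:acoustic}
Fix $\delta>0$ and a constant equilibrium $\bar M$ with moments $(\bar\varrho,0,\bar P)$. Let $(\varrho_1,U_1,P_1)$ be a smooth solution on $[0,T]\times\T^3$ of the linearization of \eqref{eq:Euler} at $(\bar\varrho,0,\bar P)$. Let $g$ be the derivative at $a=0$ of the local equilibrium with moments $(\bar\varrho,0,\bar P)+a(\varrho_1,U_1,P_1)$. Consider admissible solutions whose initial relative entropy with respect to that local equilibrium is $o(a^2)$. If $a\to0$ and $\eps\to0$ in any way, then $(F-\bar M)/a\to g$ in $L^\infty(0,T;L^1_2)$.
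\end{cor}

For $\delta=0$ we fall short of an unconditional theorem. We do remove every assumption on high velocity moments. What remains is a mild bound on the large values of $F$.

\begin{thm}[Classical particles]\label{thm:classical}
Let $\delta=0$, and let $F$ be an admissible solution satisfying one of the following conditions.
\begin{enumerate}
\item[(a)] $\|F\|_{L^p([0,T]\times\T^3\times\R^3)}\le\zeta^{-N}$ for some $p\in(1,\infty)$ and some $N\ge0$.
\item[(b)] $Q$ is the Landau operator and, for some $N\ge1$ and almost all $(t,x)$,
$$
\int F\,dv\ge\frac1N,\qquad\int F\,(1+|v|^2+|\log F|)\,dv\le N.
$$
\end{enumerate}
Then there is $C$, depending also on $p$ and $N$, such that for $\zeta\le1/C$,
$$
\HH(t)+\|F(t)-M(t)\|_{L^1_2}^2\le\zeta\,\exp\big(C\sqrt{\log(1/\zeta)}\big)\qquad\text{for a.e. }t\in[0,T].
$$
\end{thm}

Condition (b) consists of the hydrodynamic bounds of the conditional regularity theory \cite{IS}. For the Coulomb potential they are not known to imply regularity. We do not know whether the renormalized solutions of the classical equations satisfy (a), (b) or the admissibility conditions. Initial layers and shocks are not treated here.

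\subsection{Overview of the proof}
The usual method differentiates $\iint h$. Since $\eta'(M)=\alpha-|v-U|^2/(2\Theta)$, this amounts to testing the energy equation with $1/\Theta$, which produces the moment $\int|v|^2v\,F\,dv$. We differentiate instead
$$
\EE(t)=\iint\Theta(t,x)\,h\,dx\,dv .
$$
The coefficient of the kinetic energy in $\EE$ is constant, so only the total energy is needed. The variable coefficient now multiplies the entropy, and the heat flux is replaced by the entropy flux $\int v\,\eta(F)\,dv$.

This weight comes from fluid mechanics. It is the kinetic form of the relative energy of Feireisl and Novotn\'y \cite{FN}, which goes back to Dafermos \cite{Daf} and was applied to the Euler system in \cite{Feireisl,BF}. Our observation is that, at the kinetic level, it solves the problem of large velocities. Indeed, the small values of $F$ contribute to the entropy flux much less than a moment of order two. If $F\le e^{R^2}$, the large values contribute at most $R$ times the relative entropy.

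The second ingredient is a bound on the stress and on the entropy flux at a fixed point $(t,x)$. Apart from a term controlled by the dissipation, it has the form
$$
R\int h\,dv+e^{-R^2/10}.
$$
To prove it, we write the Burnett functions as divergences of explicit vector fields and test the dissipation against a wedge product. The use of wedge products is inspired by the entropy dissipation estimates of Desvillettes and Villani \cite{DV2,Des}. The linearized collision operator is never inverted. As is usual in hydrodynamic limits \cite{SRbook}, we split $F$ into a part with Gaussian decay and a remainder that is controlled linearly by $h$.

Gronwall's lemma then costs a factor $e^{CR}$. This is beaten by the error $e^{-R^2/10}$, and we conclude by choosing $R$.

\subsection{Notations and definitions}
We write $\la v\ra=(1+|v|^2)^{1/2}$, and $X\lesssim Y$ for $X\le CY$. The implicit constants depend only on $b$ and on a number $K$ such that
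\begin{equation}\label{eq:K}
|\alpha|+|U|+\Theta+\Theta^{-1}\le K.
\end{equation}
They never depend on $\eps$, $\delta$ or $R$. We shall often use
\begin{equation}\label{eq:eta}
\eta'(s)=\log\frac s{1-\delta s},\qquad\eta''(s)=\frac1{\sigma(s)}\ge\frac1s,\qquad|\eta(s)|\le s\,(1+|\log s|).
\end{equation}

\subsection{Structure of the paper}
Section~\ref{sec:eq} describes the local equilibria. Section~\ref{sec:rel} gives the weighted relative entropy inequality. The fluxes are estimated in Section~\ref{sec:flux}. The main results are proved in Section~\ref{sec:proof}, where we also discuss weak solutions.

\section{Local equilibria}\label{sec:eq}

Along with $M$ we use the function
$$
\Lambda:=\eta'(M)M-\eta(M)=-\delta^{-1}\log(1-\delta M)\qquad(\Lambda=M\text{ if }\delta=0).
$$
For any first order derivative $\partial$, with respect to a variable or to a parameter, we have
\begin{equation}\label{eq:dM}
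\partial M=\sigma(M)\,\partial\eta'(M),\qquad\partial\Lambda=M\,\partial\eta'(M).
\end{equation}

Consider first $U=0$ and $\Theta=1$, and put
$$
n(\alpha)=\int M\,dv,\qquad p(\alpha)=\frac13\int|v|^2M\,dv,\qquad\kappa(\alpha)=\frac{5p(\alpha)}{2n(\alpha)}.
$$
These are smooth functions of $(\alpha,\delta)\in\R\times[0,1]$. By \eqref{eq:dM}, $\nabla M=-\sigma(M)v$ and $\nabla\Lambda=-Mv$. Integrating by parts, we obtain
\begin{equation}\label{eq:mom}
\int\Lambda=p,\quad p'=n,\quad\int\sigma(M)=n',\quad\int|v|^2\sigma(M)=3n,\quad\int|v|^4\sigma(M)=15p.
\end{equation}
For general $U$ and $\Theta$, we have $\varrho=\Theta^{3/2}n(\alpha)$ and $P=\Theta^{5/2}p(\alpha)$.

\begin{lem}\label{lem:param}
Let $(\varrho,U,P)$ solve \eqref{eq:Euler} and satisfy \eqref{eq:Fermi}. For each $\delta\in[0,\delta_0]$, there are unique functions $\alpha$ and $\Theta>0$ such that $M$ has the moments $(\varrho,U,P)$. They depend smoothly on $(\varrho,P,\delta)$. In particular $\alpha$, $\Theta$ and $1/\Theta$ are bounded in $C^1$ uniformly in $\delta$. Moreover,
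\begin{equation}\label{eq:Euler2}
D_t\alpha=0,\qquad D_t\Theta=-\tfrac23\Theta\Div U,\qquad D_tU=-\kappa(\alpha)\nabla\Theta-\Theta\nabla\alpha.
\end{equation}
\end{lem}

\begin{proof}
We must solve $p\,n^{-5/3}(\alpha)=P\varrho^{-5/3}$. By \eqref{eq:mom} and the Cauchy--Schwarz inequality, $9n^2<15\,p\,n'$. This says exactly that $p\,n^{-5/3}$ has a negative derivative.

As $\alpha\to-\infty$, this function tends to $+\infty$. As $\alpha\to+\infty$, it tends to $\frac15(3\delta/4\pi)^{2/3}$. This is clear if $\delta=0$. If $\delta>0$, it follows from the convergence $M(\sqrt{2\alpha}\,v)\to\delta^{-1}\mathbf 1_{|v|<1}$. The first assertions now follow from the implicit function theorem and compactness.

By \eqref{eq:Euler}, $D_t(P\varrho^{-5/3})=0$, and hence $D_t\alpha=0$. The equation for $\Theta$ then follows from that for $\varrho$. Finally, $p'=n$ gives $\nabla P=\varrho\,(\kappa\nabla\Theta+\Theta\nabla\alpha)$.
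\end{proof}

\section{The weighted relative entropy}\label{sec:rel}

We write $c=v-U$, and we define the stress and the relative entropy flux by
\begin{equation}\label{eq:fluxes}
\begin{aligned}
\mathsf A&=\int\Big(c\otimes c-\frac{|c|^2}3I\Big)(F-M)\,dv,\\
\mathsf q&=\int c\,\big\{\eta(F)-\eta(M)+(\kappa-\alpha)(F-M)\big\}\,dv.
\end{aligned}
\end{equation}
Neither of them contains a moment of order three.

\begin{prop}\label{prop:rel}
For every admissible solution and almost every $t$,
\begin{equation}\label{eq:rel}
\EE(t)+\frac1\eps\int_0^t\!\!\int\Theta\,D(F)\le\EE(0)+\int_0^t\!\!\int\Big\{\nabla\Theta\cdot\mathsf q-\nabla U:\mathsf A-\tfrac23\Theta\Div U\int h\,dv\Big\}.
\end{equation}
\end{prop}

\begin{proof}
Set $\lambda=\eta'(M)$, so that $\Theta\lambda=\Theta\alpha-\frac12|c|^2$ and $h=\eta(F)-\lambda F+\Lambda$.

\medskip\noindent
{\it Step 1. The balance laws.} We have
$$
\Theta h=\tfrac12|v|^2F+\Theta\,\eta(F)+\big(\tfrac12|U|^2-\Theta\alpha-U\cdot v\big)F+\Theta\Lambda.
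$$
We apply \eqref{eq:energy} to the first term, \eqref{eq:entropy} with $\varphi=\Theta$ to the second, and \eqref{eq:cons} to the third. By linearity, \eqref{eq:cons} holds for test functions of any sign. The last term is $C^1$ and decays rapidly in $v$. Note that $\TT(\frac12|U|^2-\Theta\alpha-U\cdot v)=-\TT(\Theta\lambda)$. Hence the left-hand side of \eqref{eq:rel} is at most $\EE(0)+\int_0^t\iint\RR$, where
$$
\RR=\eta(F)\,\TT\Theta-F\,\TT(\Theta\lambda)+\TT(\Theta\Lambda).
$$
Each of these three terms is integrable, since $\TT(\Theta\lambda)=O(\la v\ra^2)$.

\medskip\noindent
{\it Step 2. A pointwise identity.} By \eqref{eq:dM}, $\TT\Lambda=M\,\TT\lambda$. Therefore
$$
\RR=h\,\TT\Theta-(F-M)\,\Theta\,\TT\lambda.
$$
Writing $\TT=D_t+c\cdot\nabla_x$ and using \eqref{eq:Euler2}, we find
\begin{align*}
\Theta\,\TT\lambda&=\Theta\,\TT\alpha+c\cdot\TT U+\frac{|c|^2}{2\Theta}\,\TT\Theta\\
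&=\Big(c\otimes c-\frac{|c|^2}3I\Big):\nabla U+\Big(\frac{|c|^2}{2\Theta}-\kappa\Big)\,c\cdot\nabla\Theta.
\end{align*}
The coefficient of $c\cdot\nabla\Theta$ in $\RR$ is thus
\begin{equation}\label{eq:cancel}
h-\Big(\frac{|c|^2}{2\Theta}-\kappa\Big)(F-M)=\eta(F)-\eta(M)+(\kappa-\alpha)(F-M).
\end{equation}
The remaining terms are $h\,D_t\Theta$ and the stress term. Integration in $v$ gives \eqref{eq:rel}.
\end{proof}

\section{Estimates on the fluxes}\label{sec:flux}

In this section $(t,x)$ is fixed. Thus $F$ is a nonnegative function of $v$ with $\delta F\le1$, and we set $\hh=\int h\,dv$. We prove the following estimate.

\begin{prop}\label{prop:flux}
For every $R\ge2$,
\begin{equation}\label{eq:flux}
|\mathsf A|+|\mathsf q|\lesssim\sqrt{D(F)\,(1+R^7\hh)}+R\,\hh+e^{-R^2/10}+\int_{\{F>e^{R^2}\}}|c|\,F\log F\,dv.
\end{equation}
In the Boltzmann case, \eqref{eq:B} is needed only for $|z|\le4R\sqrt\Theta$.
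\end{prop}

The change of variables $v\mapsto U+\sqrt\Theta\,v$ preserves $\delta$. It changes $b$ and all the integrals in \eqref{eq:flux} by factors bounded above and below. So we assume in the rest of this section that $U=0$ and $\Theta=1$. Since $\alpha$ is bounded, $M$ and $\sigma(M)$ are then comparable to $e^{-|v|^2/2}$, and $1-\delta M\gtrsim1$.

\subsection{Splitting of the density}
We set
$$
\Omega=\big\{v:\ F(v)>e^{\alpha+2-|v|^2/4}\big\},\qquad g_1=(F-M)\mathbf 1_{\Omega^c},\qquad g_2=(F-M)\mathbf 1_\Omega,
$$
and $F_1=M+g_1$. Thus $F=F_1+g_2$, with $g_2\ge0$, $0\le F_1\lesssim e^{-|v|^2/4}$ and $\delta F_1\le1$.

\begin{lem}\label{lem:split}
We have
\begin{align}
e^{|v|^2/4}\,g_1^2\lesssim h\lesssim\la v\ra^2e^{-|v|^2/4}&\qquad\text{on }\Omega^c,\label{eq:small}\\
\big(\la v\ra^2+|\log F|\big)\,F\lesssim h&\qquad\text{on }\Omega.\label{eq:large}
\end{align}
In particular,
\begin{equation}\label{eq:CKP}
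\int\la v\ra^3|g_1|\lesssim\sqrt\hh,\qquad\int\la v\ra^2g_2\lesssim\hh.
\end{equation}
\end{lem}

\begin{proof}
Since $\eta''(s)\ge1/s$, Taylor's formula gives
$$
h\ge F\log\frac FM-F+M\ge\frac{(F-M)^2}{2\max(F,M)}.
$$
This proves the lower bound in \eqref{eq:small}. The upper bound follows from the definition of $h$ and \eqref{eq:eta}.

On $\Omega$ we have $\log(F/M)\ge2+|v|^2/4$. Hence $h\ge\frac12F\log(F/M)$, and
$$
|\log F|\le\log(F/M)+|\log M|\lesssim\log(F/M).
$$
This proves \eqref{eq:large}. The bounds \eqref{eq:CKP} follow, the first by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The Burnett functions}
We call \emph{Burnett function} any of the functions
$$
\bb(v)=v\cdot Sv\qquad\text{or}\qquad\bb(v)=\big(\tfrac12|v|^2-\kappa\big)\,e\cdot v.
$$
Here $S$ is a traceless symmetric matrix with $|S|\le1$, and $e$ is a unit vector. We associate with them, respectively, the vector fields
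$$
X(v)=M\,Sv\qquad\text{or}\qquad X(v)=\big\{\big(\tfrac12|v|^2-\kappa\big)M+\Lambda\big\}\,e.
$$
We then define
$$
W(v,v_*)=M_*\,v_*\wedge X(v),\qquad E=(1+|v|^2+|v_*|^2)^{1/2}.
$$

\begin{lem}\label{lem:W}
We have $W=e^{-E^2/2}\,\widetilde W$, with $|\widetilde W|\lesssim E^3$ and $|\nabla\widetilde W|\lesssim E^2$. Moreover, for every $\phi\in C_c^\infty(\R^3)$,
\begin{equation}\label{eq:W}
\iint W\cdot\big(z\wedge(\nabla\phi-(\nabla\phi)_*)\big)\,dv\,dv_*=-k\,p\int\bb\,\sigma(M)\,\phi\,dv,
\end{equation}
where $k=3$ for the first kind of Burnett function and $k=2$ for the second.
\end{lem}

\begin{proof}
The functions $e^{|v|^2/2}M$ and $e^{|v|^2/2}\Lambda$ are equal to $e^\alpha$ times smooth functions of $\delta M$. So they are bounded, and their gradients have Gaussian decay. This gives the bounds on $\widetilde W$.

From $\nabla M=-\sigma(M)v$, $\nabla\Lambda=-Mv$ and $\tr S=0$, we get in both cases
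\begin{equation}\label{eq:divX}
\Div X=-\sigma(M)\,\bb.
\end{equation}
We also have $\int X\,dv=0$. In the first case this holds by parity. In the second it follows from \eqref{eq:mom}, since $\frac32p-\kappa n+p=0$. Finally, the matrix $Z=\int X\otimes v\,dv$ equals $pS$ in the first case and $0$ in the second.

Put $Y=\nabla\phi-(\nabla\phi)_*$. The integrand in \eqref{eq:W} is
$$
M_*\big\{(v_*\cdot z)(X\cdot Y)-(v_*\cdot Y)(X\cdot z)\big\}.
$$
In the part containing $\nabla\phi(v)$, we integrate first in $v_*$. Since $\int Mv=0$ and $\int M\,v\otimes v=pI$, the result is
$$
(-3p+p)\int X\cdot\nabla\phi\,dv.
$$
In the part containing $\nabla\phi(v_*)$, we integrate first in $v$. Since $\int X=0$ and $\tr Z=0$, the result is
$$
-\int M\,Zv\cdot\nabla\phi\,dv.
$$
This equals $-p\int X\cdot\nabla\phi$ in the first case and $0$ in the second. The left-hand side of \eqref{eq:W} is therefore $-kp\int X\cdot\nabla\phi$, and we conclude by \eqref{eq:divX}.
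\end{proof}

\subsection{Control by the dissipation}
The next lemma is the only place where the collision operator enters.

\begin{lem}\label{lem:diss}
For every Burnett function $\bb$ and every $R\ge2$,
\begin{equation}\label{eq:diss}
\Big|\int\bb\,g_1\,dv\Big|\lesssim\sqrt{D(F)\,(1+R^7\hh)}+R\,\hh+e^{-R^2/10}.
\end{equation}
\end{lem}

\begin{proof}
If $\hh\ge1$, the estimate follows from \eqref{eq:CKP}. We assume $\hh\le1$, so that $\int\la v\ra^2F\lesssim1$. Let $\chi_R=\chi(E/R)$, where $\chi$ is a smooth cutoff equal to $1$ on $[0,1]$ and supported in $[0,2]$.

\medskip\noindent
{\it Step 1. Reduction.} For each operator we shall construct a functional $\II_R$, and its version $\II$ without cutoff, such that
\begin{align}
|\II_R(F)|^2&\lesssim D(F)\iint_{E\le2R}E^9FF_*,\label{eq:I1}\\
|\II_R(F)-\II_R(F_1)|&\lesssim\iint_{E\le2R}E^3\,g_2\,F_*,\label{eq:I2}\\
|\II_R(F_1)-\II(F_1)|&\lesssim e^{-R^2/10},\label{eq:I3}\\
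\Big|\II(F_1)+kp\int\bb\,g_1\Big|&\lesssim\hh.\label{eq:I4}
\end{align}
These four bounds imply the lemma. Indeed, $E^2\le\la v\ra^2\la v_*\ra^2$. So by \eqref{eq:CKP}, the right-hand side of \eqref{eq:I2} is $O(R\hh)$. In the same way, writing $FF_*\le F_1F_{1*}+g_2F_*+Fg_{2*}$, we see that the integral in \eqref{eq:I1} is $O(1+R^7\hh)$.

\medskip\noindent
{\it Step 2. The Landau operator.} Let
$$
\Xi=\frac W{\sigma(M)\sigma(M_*)}.
$$
We have $\sigma(M)=e^{\alpha-|v|^2/2}(1-\delta M)^2$. So Lemma~\ref{lem:W} gives $|\Xi|\lesssim E^3$ and $|\nabla\Xi|\lesssim E^2$. We define $\II_R(F)$ by testing the distribution $J(F)$ of \eqref{eq:DL} against $\chi_R\Xi$. That is,
\begin{equation}\label{eq:IL}
\II_R(F)=\iint\big\{K_1\,F\sigma(F_*)+K_2\,\sigma(F)F_*\big\}\,dv\,dv_*,
\end{equation}
with $K_1=-\Div_v(\chi_R\,\Xi\wedge z)$ and $K_2=\Div_{v_*}(\chi_R\,\Xi\wedge z)$. Both kernels are $O(E^3)$, uniformly in $R$.

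Estimate \eqref{eq:I1} is the Cauchy--Schwarz inequality, since $\sigma(F)\le F$ and $|z|^{-\gamma}|\Xi|^2\lesssim E^9$. Estimate \eqref{eq:I2} holds because $\sigma$ is $1$-Lipschitz on the range of $F$ and $F_1\le F$. Estimate \eqref{eq:I3} follows from $F_1F_{1*}\lesssim e^{-E^2/4}$.

To prove \eqref{eq:I4}, we expand the polynomial expression \eqref{eq:IL}, without cutoff, at $M$. For smooth positive functions,
$$
J(F)=\sigma(F)\sigma(F_*)\;z\wedge\big(\nabla\eta'(F)-(\nabla\eta'(F))_*\big).
$$
The wedge product vanishes at $F=M$, so $\II(M)=0$. The derivative of $J$ at $M$ in a direction $g=\sigma(M)\phi$, with $\phi\in C_c^\infty$, is
$$
\sigma(M)\sigma(M_*)\;z\wedge\big(\nabla\phi-(\nabla\phi)_*\big).
$$
By \eqref{eq:W}, the linear term of $\II(M+g)$ is then $-kp\int\bb\,g$. By \eqref{eq:IL}, this linear term is the integral of $g$ against a fixed function of polynomial growth. So the formula also holds for $g=g_1$. The terms of higher order are bounded by
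$$
C\iint E^3\big\{|g_1|\,|g_{1*}|+g_1^2\,(M_*+F_{1*})\big\}\lesssim\hh,
$$
where we used \eqref{eq:small} and \eqref{eq:CKP}.

\medskip\noindent
{\it Step 3. The Boltzmann operator.} Let
$$
\Psi_0=-(\Div_v-\Div_{v_*})(W\wedge z).
$$
In the variables $(v+v_*,z)$, this is $-2\Div_z(W\wedge z)=-2\,z\cdot\curl_zW$. The field $W\wedge z$ is tangent to the spheres $\{|z|=\text{const}\}$. Hence
\begin{equation}\label{eq:mean0}
\iint\Psi_0\,\Phi\,dv\,dv_*=0\quad\text{if $\Phi$ is bounded and depends only on $v+v_*$ and $|z|$.}
\end{equation}
The factor $e^{-E^2/2}$ is radial in $z$, so its derivative does not contribute to $z\cdot\curl_zW$. Lemma~\ref{lem:W} then gives $|\Psi_0|\lesssim|z|\,E^2e^{-E^2/2}$.

At $F=M$, the functions $G$ and $G'$ have a common value $\MM$, which is comparable to $e^{-E^2/2}$. We set $\Psi=\Psi_0/\MM$, so that $|\Psi|\lesssim|z|E^2$, and we define
$$
\II_R(F)=\iiint\chi_R\,\Psi\,(G-G')\,d\varsigma\,dv\,dv_*.
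$$
We shall use freely the exchange of pre-collisional and post-collisional variables. It preserves the measure and $E$.

By \eqref{eq:B}, $\Psi^2/B\lesssim E^9$ on the support of $\chi_R$, where $|z|\le4R$. Moreover,
$$
(G'-G)\log\frac{G'}G\ge\frac{2(G'-G)^2}{G+G'},\qquad G\le FF_*,\qquad G'\le F'F_*'.
$$
So \eqref{eq:I1} follows from the Cauchy--Schwarz inequality.

Next, changing one factor at a time gives
$$
|G(F)-G(F_1)|\le g_2F_*+Fg_{2*}+F_1F_{1*}\,(g_2'+g_{2*}').
$$
Here $F_1F_{1*}\lesssim e^{-E^2/4}$, and the same bound holds for $G'$ with the variables exchanged. The last term contributes at most $C\int g_2$. This is dominated by the right-hand side of \eqref{eq:I2} up to a term $O(\hh)$, which is harmless in Step~1. Estimate \eqref{eq:I3} follows as in Step~2.

Finally, $\II(M)=0$. The derivative of $G-G'$ at $M$ in the direction $\sigma(M)\phi$ is
$$
\MM\,(\phi+\phi_*-\phi'-\phi_*').
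$$
The average of $\phi'+\phi_*'$ over $\varsigma$ depends only on $v+v_*$ and $|z|$. By \eqref{eq:mean0}, the linear term of $\II$ is therefore $\iint\Psi_0\,(\phi+\phi_*)$. After an integration by parts, this is the left-hand side of \eqref{eq:W}. As in Step~2, the linear term in the direction $g_1$ is then $-kp\int\bb\,g_1$.

Each term of higher order in $G(F_1)$ contains at least two factors $g_1$. It also contains a factor $M$ or $g_1$ at $v$, and another at $v_*$. All these factors are bounded, and $|g_1|\lesssim e^{-|v|^2/8}\sqrt h$ by \eqref{eq:small}. So each such term is at most
$$
Ce^{-E^2/8}\,(h+h_*+h'+h_*').
$$
The same holds for $G'(F_1)$. Integrating against $|\Psi|$ gives \eqref{eq:I4}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{prop:flux}]
We split the integrals \eqref{eq:fluxes} between $\Omega^c$ and $\Omega$.

\medskip\noindent
{\it Step 1. The region $\Omega^c$.} Each entry of the contribution to $\mathsf A$ has the form $\int\bb\,g_1$. By \eqref{eq:cancel}, the contribution to $\mathsf q\cdot e$ is
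$$
\int_{\Omega^c}(e\cdot v)\,h\,dv-\int\big(\tfrac12|v|^2-\kappa\big)(e\cdot v)\,g_1\,dv.
$$
We split the first integral at $|v|=R$. By \eqref{eq:small}, it is $O(R\hh+e^{-R^2/10})$. All the other terms are bounded by Lemma~\ref{lem:diss}.

\medskip\noindent
{\it Step 2. The region $\Omega$.} The contribution to $\mathsf A$ is $O(\hh)$ by \eqref{eq:CKP}. For $\mathsf q$ we use the definition \eqref{eq:fluxes} directly. On $\Omega$ we have $|\eta(M)|+M\lesssim F$. By \eqref{eq:eta} and \eqref{eq:large}, the contribution to $\mathsf q$ is at most
$$
C\hh+\int_\Omega|v|\,F\,|\log F|\,dv.
$$
We distinguish three cases in the last integral.

If $|\log F|\le R^2$, then \eqref{eq:large} gives
$$
|v|\,F\,|\log F|\le R\,|v|\,F\,|\log F|^{1/2}\le R\,\big(|v|^2+|\log F|\big)F\lesssim R\,h.
$$

If $F<e^{-R^2}$, there are two possibilities. Either $|\log F|\le R|v|$, and then $|v|F|\log F|\le R|v|^2F\lesssim R\,h$. Or $F<e^{-R|v|}$, and then
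$$
F|\log F|\lesssim F^{1/2}\le e^{-R^2/4}\,e^{-R|v|/4},
$$
which contributes $O(e^{-R^2/4})$.

The remaining case $F>e^{R^2}$ gives the last term of \eqref{eq:flux}.
\end{proof}

\begin{rem}\label{rem:sharp}
For $\delta=0$, the last term of \eqref{eq:flux} cannot be dropped. Let $F$ be the Maxwellian with unit density, velocity $u$ and temperature $e^{-|u|^2}$. As $|u|\to\infty$, we have $D(F)=0$, $\hh\simeq|u|^2$ and $|\mathsf q|\simeq|u|^3$. Such fast and extremely cold states are the reason for the extra hypothesis in Theorem~\ref{thm:classical}. The exclusion principle rules them out.
\end{rem}

\section{The Euler limit}\label{sec:proof}

\subsection{The stability estimate}
We return to the original variables and define
$$
S_R(F)=\int_{\{\log F>\max(R^2,|v|)\}}F\log^2F\,dv.
$$

\begin{prop}\label{prop:stab}
Let $\delta\in[0,1]$. Let $(\alpha,U,\Theta)$ be a $C^1$ solution of \eqref{eq:Euler2} which satisfies \eqref{eq:K} and $|\nabla U|+|\nabla\Theta|\le\aaa$. There is $C=C(K,b)$ with the following property. For every admissible solution, every $R\ge C$ with $\eps\,\aaa\,R^6\le1$, and almost every $t\le T$,
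\begin{equation}\label{eq:stab}
\HH(t)\le Ce^{C\aaa RT}\Big\{\HH(0)+T\eps\aaa^2+T\aaa\,e^{-R^2/10}+\aaa\int_0^T\!\!\int S_R(F)\,dx\,dt\Big\}.
\end{equation}
Moreover,
\begin{equation}\label{eq:L1}
\|F(t)-M(t)\|_{L^1_2}\le C\big(\sqrt{\HH(t)}+\HH(t)\big).
\end{equation}
\end{prop}

\begin{proof}
Estimate \eqref{eq:L1} follows by integrating \eqref{eq:CKP} in $x$.

For $R\ge C$, the set $\{F>e^{R^2}\}$ lies in the region where \eqref{eq:large} holds. At a point of this set where $|v|\ge\log F$, we have $|c|F\log F\lesssim\la v\ra^2F\lesssim h$. At the other points, $|c|\lesssim\log F$. So the last term of \eqref{eq:flux} is $O(\hh+S_R(F))$.

We now insert \eqref{eq:flux} into \eqref{eq:rel}. By Young's inequality and the condition $\eps\aaa R^6\le1$,
$$
C\aaa\sqrt{D(F)(1+R^7\hh)}\le\frac\Theta\eps\,D(F)+C'\eps\aaa^2+C'\aaa R\,\hh.
$$
The dissipation is absorbed by the left-hand side of \eqref{eq:rel}. Since $\HH/K\le\EE\le K\HH$, we obtain
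$$
\HH(t)\lesssim\HH(0)+\int_0^t\Big\{\aaa R\,\HH(s)+\eps\aaa^2+\aaa\,e^{-R^2/10}+\aaa\int S_R(F)\,dx\Big\}\,ds.
$$
The function $\HH$ is bounded, by admissibility. Gronwall's lemma gives \eqref{eq:stab}.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:param}, the numbers $K$ and $\aaa$ can be chosen independently of $\delta$. We take
$$
R^2=10\log\frac1{\zeta\delta}.
$$
Then $F\le1/\delta\le e^{R^2}$, so $S_R(F)=0$. Also $e^{-R^2/10}\le\zeta$. The number $R$ is large when $\zeta$ is small. Since $\zeta\ge\eps$, we have $R^2\le10\,(\log\frac1\eps+\eps^{-1/4})$, and so $\eps\aaa R^6\le1$ for small $\zeta$.

Proposition~\ref{prop:stab} now gives the bound \eqref{eq:main} for $\HH(t)$. The bound for the $L^1_2$ norm follows from \eqref{eq:L1} when $\HH(t)\le1$. When $\HH(t)\ge1$, it follows from the fact that the mass and energy of $F$ are bounded.

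For the last assertion, it remains to check that $\HH(0)\to0$. Distinguishing the cases $s\ge e^{-|v|^2}$ and $s<e^{-|v|^2}$ in \eqref{eq:eta}, we find
$$
|\eta(s)|\le C_\delta\,\la v\ra^2s+Ce^{-|v|^2/2}\qquad\text{for }0\le s\le1/\delta.
$$
Since $F_0^\eps\to M(0)$ in $L^1_2$, the generalized dominated convergence theorem gives $\eta(F_0^\eps)\to\eta(M(0))$ in $L^1$. As $\eta'(M)=O(\la v\ra^2)$, we conclude that $\HH(0)\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:semi}]
Since $\zeta\ge\eps$, we have $\log(1/\delta)=o(\log^2\eps)$, so Theorem~\ref{thm:main} applies. The exponent in \eqref{eq:main} is $o(\log\frac1\zeta)$, so the right-hand side tends to $0$. By Lemma~\ref{lem:param}, $M$ converges in $L^\infty(0,T;L^1_2)$ to the Maxwellian with the same moments as $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:acoustic}]
For small $a$, solve \eqref{eq:Euler} with the initial datum $(\bar\varrho,0,\bar P)+a(\varrho_1,U_1,P_1)_{|t=0}$. By the standard theory of symmetric hyperbolic systems \cite{Majda}, the solution exists on $[0,T]$. It equals $(\bar\varrho,0,\bar P)+a(\varrho_1,U_1,P_1)+O(a^2)$ in $C^1$.

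Let $M$ be the associated local equilibrium. Then $(M-\bar M)/a\to g$ in $L^\infty(0,T;L^1_2)$. We apply Proposition~\ref{prop:stab} with $\aaa=O(a)$ and $R^2=20\log(1/a)$. For small $a$ we have $S_R(F)=0$, $\aaa R\le1$ and $\eps\aaa R^6\le1$. Hence
$$
\HH(t)\le C\big(\HH(0)+\eps a^2+a^3\big)=o(a^2).
$$
By \eqref{eq:L1}, $F-M=o(a)$ in $L^\infty(0,T;L^1_2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
We take $R^2=C_1\log(1/\zeta)$ with $C_1\ge10$. The conditions on $R$ in Proposition~\ref{prop:stab} hold for small $\zeta$. It suffices to show that $\int_0^T\!\int S_R(F)\le C\zeta$ when $C_1$ is large.

\medskip\noindent
{\it Case (a).} Where $F>e^{R^2}$, we have $F\log^2F\le C_p\,e^{-(p-1)R^2/2}F^p$. Therefore
$$
\int_0^T\!\!\int S_R(F)\le C_p\,\zeta^{(p-1)C_1/2-Np}.
$$
This is at most $C_p\,\zeta$ for large $C_1$.

\medskip\noindent
{\it Case (b).} We use the entropy dissipation estimate of Desvillettes \cite{Des}. It states that, for $\delta=0$ and $-3\le\gamma\le0$, a function of $v$ satisfying the bounds in (b) obeys
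$$
\|\la v\ra^{-3}F\|_{L^3(\R^3)}\le C_N\,(1+D(F)).
$$
On the set defining $S_R$, we have $|v|\le\log F$ and $F>e^{R^2}$. Hence
$$
F\log^2F\le Ce^{-R^2/4}\,F^{3/2}\la v\ra^{-9/4}.
$$
By H\"older's inequality,
$$
S_R(F)\le Ce^{-R^2/4}\,\|F\|_{L^1}^{3/4}\,\|\la v\ra^{-3}F\|_{L^3}^{3/4}\le C_N\,e^{-R^2/4}\,(1+D(F)).
$$
Finally, \eqref{eq:entropy} with $\varphi=1$ and the bounds on the entropy give $\int_0^T\!\int D(F)\le C$. So $C_1=10$ is enough.
\end{proof}

\subsection{Weak solutions}\label{sec:weak}
Fix $\eps$ and $\delta>0$. Suppose that a sequence $F^j$ satisfies \eqref{eq:main}, that its initial relative entropies converge to that of $F_0$, and that $F^j\rightharpoonup F$ weakly-$*$ in $L^\infty$. The left-hand side of \eqref{eq:main} is a convex functional of $F$. So $F$ satisfies \eqref{eq:main} as well. We do not need to know that the limit is admissible.

We apply this to a bounded or hard sphere kernel $B$ satisfying \eqref{eq:B}, and to any datum $F_0\in L^1_2$ with $0\le\delta F_0\le1$. Put
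$$
B_j=B\,\mathbf 1_{|z|\le j},\qquad F_0^j=(1-\tfrac1j)F_0+\tfrac1j\,M(0).
$$
The kernel $B_j$ is integrable. The fixed point argument of Dolbeault \cite{Dol} then gives a global solution $F^j$ with $0\le\delta F^j\le1$, which conserves mass and energy and satisfies $Q(F^j)\in L^\infty_tL^1_2$. In particular \eqref{eq:cons} and \eqref{eq:energy} hold.

The loss rates of $F^j$ and of $1-\delta F^j$ are bounded. So on $[0,T]$ both functions are bounded below by $c\,e^{-C|v|^2}$, with constants depending on $j$. Hence $\eta'(F^j)=O(\la v\ra^2)$. We may then multiply the equation by $\varphi\,\eta'(F^j)$, which gives \eqref{eq:entropy}. Thus $F^j$ is admissible.

Proposition~\ref{prop:flux} uses \eqref{eq:B} only for $|z|\le4R\sqrt\Theta$. So, for large $j$, the solution $F^j$ satisfies \eqref{eq:main} with a constant independent of $j$. Every weak limit of the $F^j$ therefore satisfies \eqref{eq:main}. Such limits are the global weak solutions constructed by Lions \cite{Lions}.

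\begin{rem}
For the Landau equation with $\delta>0$, convergence of the initial moments alone would not suffice. For any bounded measurable set $\mathcal O\subset\T^3\times\R^3$, the function $F=\delta^{-1}\mathbf 1_{\mathcal O}(x-tv,v)$ satisfies $\sigma(F)=0$. It is thus an admissible solution for every $\eps$, and it moves by free transport.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BGL} C. Bardos, F. Golse, C. D. Levermore, Fluid dynamic limits of kinetic equations. I. Formal derivations, \emph{J. Stat. Phys.} 63 (1991).

\bibitem{BCGJVY} J. Bedrossian, J. Chen, M. P. Gualdani, S. Ji, V. Vicol, J. Yang, Finite time singularities in the Landau equation with very hard potentials, arXiv:2602.05981.

\bibitem{BV} F. Berthelin, A. Vasseur, From kinetic equations to multidimensional isentropic gas dynamics before shocks, \emph{SIAM J. Math. Anal.} 36 (2005).

\bibitem{BF} J. B\v rezina, E. Feireisl, Measure-valued solutions to the complete Euler system, \emph{J. Math. Soc. Japan} 70 (2018).

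\bibitem{Caflisch} R. E. Caflisch, The fluid dynamic limit of the nonlinear Boltzmann equation, \emph{Comm. Pure Appl. Math.} 33 (1980).

\bibitem{CM} K. Carrapatoso, S. Mischler, Landau equation for very soft and Coulomb potentials near Maxwellians, \emph{Ann. PDE} 3 (2017).

\bibitem{Daf} C. M. Dafermos, The second law of thermodynamics and stability, \emph{Arch. Ration. Mech. Anal.} 70 (1979).

\bibitem{Des} L. Desvillettes, Entropy dissipation estimates for the Landau equation in the Coulomb case and applications, \emph{J. Funct. Anal.} 269 (2015).

\bibitem{DV2} L. Desvillettes, C. Villani, On the spatially homogeneous Landau equation for hard potentials. II, \emph{Comm. Partial Differential Equations} 25 (2000).

\bibitem{DV} L. Desvillettes, C. Villani, On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation, \emph{Invent. Math.} 159 (2005).

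\bibitem{Dol} J. Dolbeault, Kinetic models and quantum effects: a modified Boltzmann equation for Fermi--Dirac particles, \emph{Arch. Ration. Mech. Anal.} 127 (1994).

\bibitem{DYY} R. Duan, D. Yang, H. Yu, Compressible fluid limit for smooth solutions of the Landau equation, preprint (2022).

\bibitem{Feireisl} E. Feireisl, Vanishing dissipation limit for the Navier--Stokes--Fourier system, \emph{Commun. Math. Sci.} 14 (2016).

\bibitem{FN} E. Feireisl, A. Novotn\'y, Weak--strong uniqueness property for the full Navier--Stokes--Fourier system, \emph{Arch. Ration. Mech. Anal.} 204 (2012).

\bibitem{GH} W. Golding, C. Henderson, Global smooth solutions to the inhomogeneous Landau--Fermi--Dirac equation, arXiv:2608.31071.

\bibitem{GSR} F. Golse, L. Saint-Raymond, The Navier--Stokes limit of the Boltzmann equation for bounded collision kernels, \emph{Invent. Math.} 155 (2004).

\bibitem{GS} N. Guillen, L. Silvestre, The Landau equation does not blow up, arXiv:2311.09420.

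\bibitem{Guo} Y. Guo, The Landau equation in a periodic box, \emph{Comm. Math. Phys.} 231 (2002).

\bibitem{IS} C. Imbert, L. Silvestre, Global regularity estimates for the Boltzmann equation without cut-off, \emph{J. Amer. Math. Soc.} 35 (2022).

\bibitem{JLM} N. Jiang, C. D. Levermore, N. Masmoudi, Remarks on the acoustic limit for the Boltzmann equation, \emph{Comm. Partial Differential Equations} 35 (2010).

\bibitem{JSWZZ} N. Jiang, F. Shao, D. Wei, Z. Zhang, K. Zhou, On blow-up for the cut-off Boltzmann equation with very hard potentials, arXiv:2611.02970.

\bibitem{JZ} N. Jiang, K. Zhou, The compressible Euler and acoustic limits from quantum Boltzmann equation with Fermi--Dirac statistics, \emph{Comm. Math. Phys.} 405 (2024).

\bibitem{Lions} P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications. III, \emph{J. Math. Kyoto Univ.} 34 (1994).

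\bibitem{LM} P.-L. Lions, N. Masmoudi, From the Boltzmann equations to the equations of incompressible fluid mechanics. I, II, \emph{Arch. Ration. Mech. Anal.} 158 (2001).

\bibitem{Majda} A. Majda, \emph{Compressible fluid flow and systems of conservation laws in several space variables}, Springer, 1984.

\bibitem{NY} B. Nachtergaele, H.-T. Yau, Derivation of the Euler equations from quantum dynamics, \emph{Comm. Math. Phys.} 243 (2003).

\bibitem{Nishida} T. Nishida, Fluid dynamical limit of the nonlinear Boltzmann equation to the level of the compressible Euler equation, \emph{Comm. Math. Phys.} 61 (1978).

\bibitem{OVY} S. Olla, S. R. S. Varadhan, H.-T. Yau, Hydrodynamical limit for a Hamiltonian system with weak noise, \emph{Comm. Math. Phys.} 155 (1993).

\bibitem{SR03} L. Saint-Raymond, Convergence of solutions to the Boltzmann equation in the incompressible Euler limit, \emph{Arch. Ration. Mech. Anal.} 166 (2003).

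\bibitem{SRbook} L. Saint-Raymond, \emph{Hydrodynamic limits of the Boltzmann equation}, Lecture Notes in Math. 1971, Springer, 2009.

\end{thebibliography}

\end{document}
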